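\documentclass[11pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=3cm]{geometry}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}

\newcommand{\bN}{\mathbb N}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\bR}{\mathbb R}
\newcommand{\bT}{\mathbb T}
\newcommand{\bP}{\mathbb P}
\newcommand{\bE}{\mathbb E}
\newcommand{\bx}{\mathbf x}
\newcommand{\by}{\mathbf y}
\newcommand{\bt}{\mathbf t}
\newcommand{\bv}{\mathbf v}
\newcommand{\bw}{\mathbf w}
\newcommand{\bp}{\mathbf p}
\newcommand{\bd}{\mathbf d}
\newcommand{\bxi}{\boldsymbol\xi}
\newcommand{\btau}{\boldsymbol\tau}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cQ}{\mathcal Q}
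\newcommand{\cT}{\mathcal T}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\fg}{\mathfrak g}
\newcommand{\sP}{\mathsf P}
\newcommand{\sJ}{\mathsf J}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\Lip}[1]{\|#1\|_{\mathrm{Lip}}}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\sys}{sys}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\diag}{diag}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\title[Diophantine approximation for invariant measures]{The theorems of Khinchin and Gallagher for $\times b$-invariant measures}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\mu$ be an ergodic $\times b$-invariant measure on the $k$-torus, none of whose circle factors has zero entropy. We prove that $\mu$ obeys Khinchin's theorem and the divergence half of Gallagher's theorem. If each coordinate has positive entropy relative to the others, then $\mu$ obeys Gallagher's theorem in full. No self-similarity, Gibbs property or rate of mixing is assumed.
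\end{abstract}

\maketitle

\section{Introduction}

\subsection{Two classical zero--one laws}

Let $\|x\|$ be the distance from $x\in\bR$ to the nearest integer, and let $\psi:\bN\to[0,1)$. Let $W_k(\psi)$ be the set of $\bx\in[0,1)^k$ for which
\[
\max\{\|nx_1\|,\dots,\|nx_k\|\}<\psi(n)
\]
for infinitely many $n\in\bN$. Define $W_k^\times(\psi)$ in the same way, with the product $\|nx_1\|\cdots\|nx_k\|$ in place of the maximum.

\begin{thm}[Khinchin \cite{Khi}]\label{Khinchin}
If $\psi$ is non-increasing, then $W_k(\psi)$ has Lebesgue measure $0$ when $\sum_n\psi(n)^k$ converges, and $1$ when it diverges.
\end{thm}

\begin{thm}[Gallagher \cite{Gal}]\label{Gallagher}
If $\psi$ is non-increasing, then $W_k^\times(\psi)$ has Lebesgue measure $0$ when $\sum_n\psi(n)(\log n)^{k-1}$ converges, and $1$ when it diverges.
\end{thm}

\subsection{Diophantine approximation on fractals}

Following Chow and Yu \cite{CY}, we call a probability measure \emph{Khinchin} if it can replace Lebesgue measure in Theorem \ref{Khinchin}, and \emph{Gallagher} if it can do so in Theorem \ref{Gallagher}. Chow and Yu proposed that natural measures should have both properties, barring simple obstructions. They made this a conjecture for \emph{missing-digit measures} not supported on a hyperplane. These are the laws of random points whose base $b$ digits are independent and identically distributed. They proved the conjecture when the Fourier $\ell^1$ dimension exceeds $k-\frac{k-1}{k+1}$, assuming for the Gallagher property that the measure is a suitable product.

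The two sides of each dichotomy are separated by a logarithmic factor, so proofs need strong error terms, and independence of the digits supplies them. A sequence of digits that is merely stationary and ergodic comes with no error terms at all. We show that the dichotomies hold nonetheless.

Fix an integer $b\ge2$. We identify $[0,1)^k$ with $\bT^k=\bR^k/\bZ^k$, and let $T\bx=b\bx$. Let $h(\mu)$ be the entropy, in base $b$, of a $T$-invariant probability measure $\mu$. If $\mu$ is ergodic, then $h(\mu)$ is its Hausdorff dimension. Let $\pi_j$ be the map that deletes the $j$th coordinate.

\begin{defn}
An ergodic $T$-invariant probability measure $\mu$ on $\bT^k$ is
\begin{itemize}
\item \emph{non-degenerate} if its image under $\bx\mapsto\bxi\cdot\bx\in\bT$ has positive entropy for every non-zero $\bxi\in\bZ^k$,
\item \emph{strongly non-degenerate} if $h(\mu)>h(\pi_j\mu)$ for $1\le j\le k$.
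\end{itemize}
\end{defn}

The second condition implies the first, since $\bx\mapsto(\pi_j\bx,\bxi\cdot\bx)$ is finite-to-one when $\xi_j\ne0$. For $k=1$, both say that $h(\mu)>0$. Both can hold with $h(\mu)$ arbitrarily small.

\begin{thm}[Main theorem]\label{main}
Let $\mu$ be an ergodic $T$-invariant probability measure on $\bT^k$. If $\mu$ is non-degenerate, then it is Khinchin. If $\mu$ is strongly non-degenerate, then it is also Gallagher.
\end{thm}

\begin{cor}\label{maincor}
The following measures on $\bT^k$ are Khinchin and Gallagher.
\begin{enumerate}[(a)]
\item Every ergodic $T$-invariant probability measure of dimension greater than $k-1$.
\item Every product $\mu_1\times\dots\times\mu_k$ of ergodic $T$-invariant probability measures on $\bT$ of positive dimension.
\end{enumerate}
\end{cor}

\begin{proof}
Part (a) holds because $h(\pi_j\mu)\le k-1$. In (b), almost every ergodic component has marginals $\mu_1,\dots,\mu_k$. Its entropy is at most $\sum_ih(\mu_i)$, with equality on average and hence almost surely. Its image under $\pi_j$ has entropy at most $\sum_{i\ne j}h(\mu_i)$. Thus almost every component is strongly non-degenerate.
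\end{proof}

\begin{rem}
Some assumption on entropy is needed. The invariant measure of a Sturmian subshift is ergodic and non-atomic, but it is carried by numbers of irrationality exponent greater than $2.5$, see \cite{BK}. It is therefore not Khinchin.

A missing-digit measure that is not supported on a hyperplane is non-degenerate. It is strongly non-degenerate if, for each $j$, two of its digits differ in the $j$th coordinate alone. This holds, for instance, for the natural measures on the Cantor dust, the right-angled Sierpi\'nski triangle and the Menger sponge.
\end{rem}

\subsection{Related work}

For general invariant measures, earlier results concern particular functions $\psi$. Einsiedler, Fishman and Shapira \cite{EFS} used measure rigidity to show that if $k=1$ and $h(\mu)>0$, then $\mu(W_1(\psi))=1$ for $\psi(n)=\eps/n$. It follows from the work of Das, Fishman, Simmons and Urba\'nski \cite{DFSU} that if $h(\mu)>k-1$, then $\mu(W_k^\times(\psi))=0$ for $\psi(n)=n^{-1-\eps}$.

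Much more is known in the presence of self-similarity. After work of Simmons--Weiss \cite{SW} and Khalil--Luethi \cite{KL}, the Khinchin property was settled in that setting.

\begin{thm}[B\'enard--He--Zhang \cite{BHZ1,BHZ2}]
A self-similar measure on $\bR^k$ that is not supported on an affine hyperplane is Khinchin.
\end{thm}

Weighted versions for products of self-similar measures were recently obtained by Aggarwal--Gorodnik \cite{AG} and Zhang \cite{Zha}, for weights that stay away from zero. Images of self-similar measures were studied by Shao \cite{Sha}. Gallagher's theorem involves all weights at once, including those that degenerate.

\subsection{More refined results}

We say that a measure is \emph{convergent Khinchin}, \emph{divergent Khinchin}, \emph{convergent Gallagher} or \emph{divergent Gallagher} if it obeys the corresponding half of Theorem \ref{Khinchin} or \ref{Gallagher}. Theorem \ref{main} is contained in the next two statements.

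\begin{thm}[Convergence theory]\label{convergence}
A non-degenerate measure is convergent Khinchin. A strongly non-degenerate measure is convergent Gallagher.
\end{thm}

\begin{thm}[Divergence theory]\label{divergence}
A non-degenerate measure is divergent Khinchin and divergent Gallagher.
\end{thm}

In particular, almost every point of any non-degenerate measure satisfies Littlewood's conjecture in the strong form
\[
\liminf_{n\to\infty}n(\log n)^k\|nx_1\|\cdots\|nx_k\|=0.
\]
We expect that non-degeneracy also suffices for the convergent Gallagher property, but we do not prove this. Nor do we treat inhomogeneous approximation.

\subsection{Methods}

Whether $\bx$ has a good approximation with denominator between $b^N$ and $b^{(1+\eps)N}$ can be read off from a single lattice, which depends on $O(N)$ digits of $\bx$. We cut these digits into a bounded number of blocks, and compare $\mu$ with the measure that makes the blocks independent. For the latter, once atypical blocks are discarded, the lattice equidistributes with an exponentially small error.

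The relative entropy of the two measures is $N\eps_N$, which may be very large. However, $\eps_N$ is a difference of block entropies, so its sum over dyadic $N$ telescopes and is finite. It remains to gain a factor of $N$. By invariance, we may average over the points $T^i\bx$ with $0\le i<cN$. Their lattices form a path of Hecke neighbours, along which we have a Chernoff bound. The entropy inequality then shows that, up to constants, the probability of a good approximation differs from the expected one by a small relative error plus $\eps_N$. A summable error of this kind does not affect either dichotomy.

Several ingredients are adapted from earlier work. Our equidistribution theorem follows the plan of B\'enard--He \cite{BH} and B\'enard--He--Zhang \cite{BHZ1,BHZ2}: obtain positive dimension, increase it with a projection theorem, and finish with a spectral gap. We give a full proof, because we need uniformity over blocks of unbounded length. The reduction to equal weights for product measures is that of \cite{KM12,AG,Zha}, and our non-divergence estimate uses the simplex lemma as in \cite{PV}. The link between $\times b$-invariance and Hecke correspondences was exploited in \cite{EFS,KL}. Chernoff bounds for walks on expanders go back to Gillman \cite{Gil}, and were applied to Hecke paths in \cite{EMV}.

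\subsection*{Organisation}

In \S\ref{prep} we fix the setup and state a transference principle. The equidistribution theorem occupies \S\ref{walk} and \S\ref{weights}, and the Chernoff bound is proved in \S\ref{hecke}. We combine them in \S\ref{transfer} to prove the transference principle, and deduce Theorems \ref{convergence} and \ref{divergence} in \S\ref{final}. Appendix \ref{appendix} derives the consequences of the entropy hypotheses that we use.

\subsection*{Notation}

We use the symbols $\ll$, $\gg$, $\asymp$, $O$ and $o$ in the usual way. Implied constants, and the positive constants $C$ and $c$, may depend on $b$, $k$, $\mu$ and on anything declared to be fixed. The values of $C$ and $c$ may change from one statement to the next. We write $|\cdot|$ for the Euclidean norm and $e(x)=e^{2\pi ix}$. Hyperplanes are affine.

\section{Preparation}\label{prep}

\subsection{Words and sources}

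A \emph{word} of length $n$ is a string $w$ of $n$ digits from $\{0,\dots,b-1\}^k$. It determines a closed cube $Q_w\subseteq[0,1]^k$ of side $b^{-n}$. Every random point below comes with a sequence of digits $\bd_1,\bd_2,\dots$, on which $T$ acts as the shift. In particular, we regard $\mu$ as a shift-invariant measure. We write $\mu[w]$ for the probability that the sequence begins with $w$, and $H_n$ for the entropy, in base $b$, of the first $n$ digits.

\begin{lem}[Typical words]\label{typical}
Let $\mu$ be non-degenerate. There are $\kappa\in(0,1)$ and sets $\cT_L$ of words of length $L$ such that, for every $A>0$ and $\mu$-almost every $\bx$,
\begin{equation}\label{eventually}
\bd_{s+1}\cdots\bd_{s+L}\in\cT_L\qquad(0\le s\le AL)
\end{equation}
for all large $L$, and such that, for all large $L$ and all hyperplanes $H$,
\begin{equation}\label{typA}
\sum_{w\in\cT_L:\ Q_w\cap H\ne\emptyset}\mu[w]\le b^{-\kappa L}.
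\end{equation}
If $\mu$ is strongly non-degenerate, then the same holds with \eqref{typA} replaced by
\begin{equation}\label{typB}
\mu[w]\le b^{-\kappa L}(\pi_j\mu)[\pi_jw]\qquad(w\in\cT_L,\ 1\le j\le k).
\end{equation}
\end{lem}

This is proved in Appendix \ref{appendix}. We will compare $\mu$ with measures of the following kind. Here $\kappa\in(0,1)$ is fixed, and $\ell$ is any sufficiently large integer.

\begin{defn}
A random point of $[0,1]^r$ is a \emph{$(\kappa,\ell)$-source} if its consecutive blocks of $\ell$ digits are independent, and every block $w$ except possibly the first satisfies
\[
\bP(Q_w\cap H\ne\emptyset)\le b^{-\kappa\ell}
\]
for all hyperplanes $H\subset\bR^r$.
\end{defn}

Deleting some initial blocks from a source leaves a source, which is independent of the deleted blocks.

\begin{lem}\label{sources}
Let $\bx$ be a $(\kappa,\ell)$-source, and let $s\ge0$.
\begin{enumerate}[(a)]
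\item If $H$ is a hyperplane, then $\bP(\dist(\bx,H)\le b^{-s})\ll b^{2\ell-\kappa s}$.
\item A bounded number of independent $(\kappa,\ell)$-sources, written side by side, form a $(\kappa/2,\ell)$-source.
\item If $f$ is a real polynomial of bounded degree whose largest coefficient has absolute value $1$, then $\bP(|f(\bx)|\le b^{-s})\le b^{C\ell-cs}$.
\end{enumerate}
\end{lem}

\begin{proof}
A cube of side $\delta$ that comes within $O(\delta)$ of $H$ meets one of $O(1)$ translates of $H$, which depend only on $H$ and $\delta$. By induction, the cube of the first $n$ blocks meets a given hyperplane with probability at most $b^{-\kappa\ell(n-1)}$. Taking $n=\lfloor s/\ell\rfloor$ gives (a). For (b), fix the blocks of all the sources except the one on which the normal vector has its largest component, and apply the first sentence.

For (c) we induct on the degree. If the non-constant coefficients are all small enough, then $|f|\ge1/2$ on the unit cube. Otherwise, applying the inductive hypothesis to a partial derivative, we may discard the event that $|\nabla f(\bx)|<b^{-s/4}$. Condition on the first $n$ digits, where $n$ is the least multiple of $\ell$ with $n\ge s/2$. If the resulting cube contains a point where $|\nabla f|\ge b^{-s/4}$, then by Taylor's theorem the part of it where $|f|\le b^{-s}$ lies within $O(b^{-3s/4})$ of a hyperplane. Now rescale and apply (a).
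\end{proof}

\subsection{Setup}

Let $1\le r\le k$, and write $\bx=(\bx',\bx'')\in\bR^r\times\bR^{k-r}$. The coordinates $\bx'$ will be approximated to a power of the denominator, and the coordinates $\bx''$ only weakly. Let $G=\SL_{r+1}(\bR)$, with a right-invariant Riemannian metric. For $\bt\in\bR^r$ we put $t_0=t_1+\dots+t_r$ and
\[
g_\bt=\diag(b^{t_1},\dots,b^{t_r},b^{-t_0}),\qquad
a_s=g_{(s,\dots,s)/(r+1)},\qquad
u(\by)=\begin{pmatrix}I_r&\by\\0&1\end{pmatrix}.
\]
Conjugation by $g_\bt$ multiplies $y_i$ by $b^{t_0+t_i}$. In particular, $a_su(\by)a_{-s}=u(b^s\by)$.

Let $\cX$ be the space of unimodular lattices $\Lambda\subset\bR^{r+1}$, and let $\sys(\Lambda)$ be the length of a shortest non-zero vector of $\Lambda$. The injectivity radius of $\cX$ at $\Lambda$ is $\gg\sys(\Lambda)^{r+1}$. For $q\in\bN$, let $\cX(q)$ be the space of pairs $(\Lambda,\Lambda')$ with $\Lambda\in\cX$ and $\Lambda/\Lambda'$ cyclic of order $q$. Thus $\cX(q)=G/\Gamma_0(q)$, where $\Gamma_0(q)$ is the stabiliser of $\bZ^r\times q\bZ$ in $\SL_{r+1}(\bZ)$. This covers $\cX$ with degree at most $q^{r+1}$.

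Let $\cY(q)$ be the space of triples $(\Lambda,\Lambda',\chi)$, where $(\Lambda,\Lambda')\in\cX(q)$ and $\chi:\Lambda\to\bT^{k-r}$ is a homomorphism. Put $\cY=\cY(1)$. If $r=k$, then $\cY(q)=\cX(q)$. An integral over one of these spaces is taken with respect to the natural probability measure: the $G$-invariant one on $\cX(q)$, and Haar measure in the variable $\chi$.

An element $g\in G$ sends $(\Lambda,\Lambda',\chi)$ to $(g\Lambda,g\Lambda',\chi\circ g^{-1})$. A linear map $\lambda:\bR^{r+1}\to\bR^{k-r}$ can be added to $\chi$, and we write this as $z\mapsto z+\lambda$. For a real function $F$ on $\cY(q)$ or $\cX(q)$, let $\Lip F$ be the least $A$ such that
\[
|F(z)|\le A,\qquad|F(gz)-F(z)|\le A\dist(g,1),\qquad|F(z+\lambda)-F(z)|\le A|\lambda|
\]
for all $z,g,\lambda$. Finally, we define $z_\bt(\bx)=(\Lambda,\Lambda',\chi)\in\cY(q)$ by
\[
\Lambda=g_\bt u(\bx')\bZ^{r+1},\qquad\Lambda'=g_\bt u(\bx')(\bZ^r\times q\bZ),\qquad\chi(g_\bt u(\bx')(\bp,n))=n\bx''.
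\]
This depends only on $\bx$ modulo $\bZ^k$. The level $q$ will be clear from the context. For $\bt\in[0,\infty)^r$ we have
\begin{equation}\label{continuity}
F(z_\bt(\bx))-F(z_\bt(\by))\ll\Lip F\,b^{2t_0}|\bx-\by|.
\end{equation}

\subsection{The transference principle}

Both of our Diophantine theorems will follow from a Borel--Cantelli lemma for lacunary times and exponentially rough targets.

\begin{thm}[Transference principle]\label{TP}
Let $\mu$ be non-degenerate, let $1\le r\le k$, and let $\delta>0$. There exists $c>0$ with the following property. Let $\rho>1$, and let $\bv\in[\delta,1]^r$ with $v_1+\dots+v_r=1$. Assume that either $r=k$ and $v_1=\dots=v_k$, or $\mu$ is strongly non-degenerate. For $\nu\in\bN$, let $F_\nu:\cY\to[0,1]$ satisfy $\Lip{F_\nu}\ll b^{c\rho^\nu}$. Then, for $\mu$-almost every $\bx$,
\[
\sum_{\nu\le n}F_\nu(z_{\rho^\nu\bv}(\bx))=(1+o(1))\sum_{\nu\le n}\int F_\nu+O_\bx(1)\qquad(n\to\infty).
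\]
\end{thm}

\subsection{Tools from the literature}

The first is Bourgain's projection theorem \cite{Bou}, in the form given by He \cite[Theorem 1]{He}. The exponent of $\#A$ is fixed there, and the uniformity below follows by compactness.

\begin{thm}\label{bourgain}
Let $n\ge2$ and $\sigma>0$. There exists $\eps>0$ such that the following holds for small $\delta>0$. Let $A\subset[0,1]^n$ be $\delta$-separated with $\delta^{-\sigma}\le\#A\le\delta^{\sigma-n}$, and let $\bv$ be a random unit vector. Suppose that for all $\rho\ge\delta$, all balls $B$ of radius $\rho$ and all unit vectors $\bv'$,
\[
\#(A\cap B)\le\delta^{-\eps}\rho^\sigma\#A,\qquad\bP(|\bv\cdot\bv'|\le\rho)\le\delta^{-\eps}\rho^\sigma.
\]
Then, with probability at least $1-\delta^\eps$, for every $A'\subseteq A$ with $\#A'\ge\delta^\eps\#A$ it takes at least $\delta^{-\eps}(\#A)^{1/n}$ intervals of length $\delta$ to cover $\bv\cdot A'$.
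\end{thm}

\begin{thm}\label{gap}
\begin{enumerate}[(a)]
\item There exists $c>0$ such that if $F:\cX(q)\to\bR$ has mean zero and $g\in G$, then $\int F\cdot(F\circ g)\ll|g|^{-c}\Lip F^2$, uniformly in $q$.
\item As $n\to\infty$ through multiples of $r+1$, the normalised Hecke operator attached to $\Gamma_0(b)a_{-n}\Gamma_0(b)$ has norm $o(1)$ on the mean-zero functions in $L^2(\cX(b))$.
\end{enumerate}
\end{thm}

Part (a) is the decay of matrix coefficients that results from a uniform spectral gap, due to Selberg for $r=1$ and to Kazhdan for $r\ge2$. See \cite[\S2.4]{KM96} for smooth functions; the Lipschitz case follows by mollifying. Part (b) is a case of \cite[Theorem 1.1]{COU}.

\begin{thm}[{Siegel \cite{Sie}, Athreya--Margulis \cite[Theorem 2.2]{AM}}]\label{random}
Let $\Lambda\in\cX$ be distributed according to the invariant measure. If $f\ge0$ is measurable on $\bR^{r+1}$, then $\bE\sum_{\bw\in\Lambda\setminus\{0\}}f(\bw)=\int f$. If $\Omega\subset\bR^{r+1}$ is measurable, then $\Lambda\setminus\{0\}$ misses $\Omega$ with probability $O(1/\vol\Omega)$.
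\end{thm}

\section{Equidistribution of a random walk}\label{walk}

In this section, $\bx$ is a $(\kappa,\ell)$-source in $[0,1]^r$, and $\bx|_n$ is its truncation to $n$ digits. Let $z_0$ be a random point of $\cX(q)$ that is independent of $\bx$ and takes finitely many values. For $n\ge0$ a multiple of $\ell$, put
\[
z_n=a_nu(\bx|_n)z_0,
\]
and let $\Lambda_n$ be the image of $z_n$ in $\cX$. If $t$ is also a multiple of $\ell$, then
\begin{equation}\label{step}
z_{n+t}=a_tu(\by)z_n,
\end{equation}
where $\by=(T^n\bx)|_t$ is independent of $z_n$.

\begin{thm}\label{walkthm}
Fix $\kappa\in(0,1)$ and $K>0$. There are $C,c>0$ such that if $N\ge C\ell$ is a multiple of $\ell$ and
\begin{equation}\label{nondiv}
\bP(\sys(\Lambda_n)<b^{-s})\le b^{K\ell-\kappa s}\qquad(n\le N,\ s\ge0),
\end{equation}
then every $F:\cX(q)\to\bR$ satisfies
\[
\bE F(z_N)-\int F\ll q^{r+1}b^{-cN}\Lip F.
\]
\end{thm}

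\subsection{Information}

For discrete random variables $A$ and $B$, let $\iota(A\mid B)$ be the random variable obtained by evaluating $-\log_b\bP(A=\alpha\mid B=\beta)$ at $(\alpha,\beta)=(A,B)$. Define $\iota(A)$ similarly. These are non-negative and obey the chain rule. For a vector $W$, let $[W]_s$ be the half-open $b$-adic cube of side $b^{-s}$ that contains it.

Let $t$ be a multiple of $\ell$. An event is \emph{negligible} if there are constants $C,c>0$ such that its probability is at most $b^{-ct}$ whenever $t\ge C\ell$. The constants never depend on the laws of the random variables involved. In particular, a union of $O(t)$ uniformly negligible events is negligible. We write $U\lesssim V$ if the event $U>V+\eps t$ is negligible for every fixed $\eps>0$, and $U\approx V$ if $U\lesssim V\lesssim U$. We say that $B$ \emph{controls} $A$ if, for every fixed $\eps>0$, each value of $B$ is compatible with at most $b^{\eps t}$ values of $A$ outside a negligible event.

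The variable $b^{\iota(A\mid B,B')-\iota(A\mid B)}$ has expectation at most $1$, so
\[
\iota(A\mid B,B')\lesssim\iota(A\mid B).
\]
If $B$ controls $A$, then $\iota(A\mid B)\approx0$, because $b^{\eps t}$ values of conditional probability below $b^{-2\eps t}$ have total mass at most $b^{-\eps t}$. The chain rule now gives two rules that we use freely:
\begin{itemize}
\item if $(A',B)$ controls $A$, then $\iota(A\mid B)\lesssim\iota(A'\mid B)$;
\item if $B'$ controls $B$, then $\iota(A\mid B')\lesssim\iota(A\mid B)$.
\end{itemize}

\begin{lem}\label{pointwise}
Fix $n\ge2$ and $\sigma>0$. There exists $c_0>0$ such that the following holds for large $t$. Let $W\in[0,1]^n$ be a random vector, and let $\bv$ be an independent random unit vector, each taking finitely many values. Suppose $\bP(|\bv\cdot\bv'|\le b^{-s})\le b^{c_0t-\sigma s}$ for all unit vectors $\bv'$ and $0\le s\le t$. Then, with probability at least $1-b^{-c_0t}$, the conditions
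\[
\iota([W]_s)\ge\sigma s-c_0t\quad(s=0,\dots,t),\qquad\iota([W]_t)\le(n-\sigma)t
\]
imply that $\iota([\bv\cdot W]_t\mid\bv)\ge\iota([W]_t)/n+c_0t$.
\end{lem}

\begin{proof}
Suppose not. Then there is an integer $j$ such that the event $\cE$, on which the implication fails and $j\le\iota([W]_t)<j+1$, has probability at least $2b^{-2c_0t}$. Let $A$ be the set of centres of the cubes $[W]_t$ that occur on $\cE$. Each such cube has probability in $(b^{-j-1},b^{-j}]$. Hence $b^{j-2c_0t}\le\#A\le b^{j+1}$, and a $b$-adic cube of side $b^{-s}\ge b^{-t}$ contains at most $b^{j+1+c_0t-\sigma s}$ points of $A$.

With probability at least $b^{-2c_0t}$ we have $\bP(\cE\mid\bv)\ge b^{-2c_0t}$. For such $\bv$, the cubes that occur together with $\bv$ on $\cE$ give a subset $A'\subseteq A$ with $\#A'\ge b^{j-2c_0t}$. Each value of $[\bv\cdot W]_t$ that occurs on $\cE$ has conditional probability at least $b^{-(j+1)/n-c_0t}$. So $\bv\cdot A'$ is covered by $O(b^{j/n+c_0t})$ intervals of length $b^{-t}$. If $c_0$ is small, this contradicts Theorem \ref{bourgain}, applied with $\sigma/2$.
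\end{proof}

\subsection{Two families of projections}

Let $\fg=\mathfrak{sl}_{r+1}(\bR)$, and put
\[
D=\dim\fg=r(r+2),\qquad\theta=\frac1{r+2}.
\]
We identify $\fg$ with $\bR^D$ by omitting the last diagonal entry. Write $Z\in\fg$ in blocks $Z_{11},Z_{12},Z_{21},Z_{22}$, where $Z_{11}$ is $r\times r$. Conjugation by $u(\by)$ does not change the row $Z_{21}$. Let $\sJ_\by Z$ consist of the other three blocks of $u(\by)Zu(-\by)$, and let $\sP_\by Z$ be its upper right block. Thus
\begin{equation}\label{Pformula}
\sP_\by Z=Z_{12}+(Z_{22}-Z_{11})\by-(Z_{21}\by)\by\in\bR^r.
\end{equation}

\begin{lem}\label{linear}
Let $\by$ be the truncation to $t$ digits of a $(\kappa,\ell)$-source in $[0,1]^r$. Let $Z\in[0,1)^D$ be independent of $\by$ and take finitely many values. Put
\[
d_s=\iota([Z]_s),\qquad\eta=\iota([\sP_\by Z]_t\mid\by),\qquad\eta'=\iota([Z]_t\mid\by,[\sJ_\by Z]_t).
\]
\begin{enumerate}[(a)]
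\item We have $\eta'\lesssim\theta d_t\lesssim\eta$.
\item For fixed $\sigma>0$, there exists $c_1>0$ such that the following event is negligible:
\begin{equation}\label{nogain}
d_s\ge\sigma s-c_1t\quad(s=0,\dots,t),\qquad d_t\le(D-\sigma+c_1)t,\qquad\eta\le\eta'+c_1t.
\end{equation}
\end{enumerate}
\end{lem}

\begin{proof}
Let $\by_0,\dots,\by_{r+1}$ be independent copies of $\by$, independent of $Z$. We write $\sP_i,\sJ_i,\eta_i,\eta_i'$ for the objects attached to $\by_i$. All information is tacitly conditioned on $\by_0,\dots,\by_{r+1}$, which changes none of $d_s,\eta_i,\eta_i'$. We make two remarks.

First, an event defined in terms of $(Z,\by)$ is negligible if its simultaneous occurrence for all the pairs $(Z,\by_i)$ is negligible. This follows from H\"older's inequality. Second, by Lemma \ref{sources}, a fixed non-zero polynomial in $\by_0,\dots,\by_{r+1}$ has absolute value at least $b^{-\eps t}$ outside a negligible event, for any fixed $\eps>0$. So if a square matrix depends polynomially on the $\by_i$ and is generically invertible, then we may assume that its inverse has norm at most $b^{\eps t}$.

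(a) We have $\sP_iZ=0$ if and only if $(-\by_i,1)$ is an eigenvector of $Z$. A matrix with $r+2$ eigenvectors in general position is scalar. Hence $Z\mapsto(\sP_0Z,\dots,\sP_{r+1}Z)$ is generically an isomorphism, and the cubes $[\sP_iZ]_t$ together control $[Z]_t$. Therefore $d_t\lesssim\sum_i\eta_i$, and the first remark gives $\theta d_t\lesssim\eta$.

The kernel of $\sJ_i$ has dimension $r$, and it is the annihilator of $\ker\sP_i$ under the trace form. So $\fg$ is generically the direct sum of the spaces $\ker\sJ_i$. Write $Z=\sum_iZ^{(i)}$ accordingly. Then $[\sJ_iZ]_t$ controls $[Z^{(j)}]_t$ for $j\ne i$, and together with $[Z^{(i)}]_t$ it controls $[Z]_t$. Hence
\[
d_t\gtrsim\sum_i\iota\big([Z^{(i)}]_t\mid[Z^{(j)}]_t,\ j<i\big)\gtrsim\sum_i\iota\big([Z^{(i)}]_t\mid[\sJ_iZ]_t\big)\gtrsim\sum_i\eta_i',
\]
and so $\eta'\lesssim\theta d_t$.

(b) We work on the event that \eqref{nogain} holds for every $\by_i$, and discard negligible events as we go. By (a),
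\begin{equation}\label{tight}
\eta_i=\theta d_t+O(c_1t),\qquad\eta_i'=\theta d_t+O(c_1t).
\end{equation}
If $r=1$, then $\sP_yZ=Z_{12}-2yZ_{11}-y^2Z_{21}$. By Lemma \ref{sources}(c), we may apply Lemma \ref{pointwise} with $n=3$. This gives $\eta_0\gtrsim d_t/3+c_0t$, which contradicts \eqref{tight} if $c_1$ is small.

Now let $r\ge2$. Applying (a) to the law of $Z$ conditioned on $[Z]_s$ gives
\[
\iota([Z]_t\mid[\sJ_iZ]_t,[Z]_s)\lesssim\theta(d_t-d_s).
\]
Given $[\sJ_iZ]_t$, the cubes $[Z]_s$ and $[Z_{21}]_s$ control each other. So, by the chain rule and \eqref{tight},
\begin{align*}
\iota([Z_{21}]_s\mid[\sJ_iZ]_t)&\ge\theta d_s-O(c_1t)\ge\theta\sigma s-O(c_1t)\qquad(s=0,\dots,t),\\
\iota([Z_{21}]_t\mid[\sJ_iZ]_t)&\approx\eta_i'\le(r-\theta\sigma)t+O(c_1t).
\end{align*}
For $1\le i\le r$, let $\bv_i$ be a unit vector in the direction of $\by_0-\by_i$. Condition on $\by_i$ and $[\sJ_iZ]_t$. Then $\bv_i$ is independent of $Z_{21}$, and by Lemma \ref{sources}(a) we may apply Lemma \ref{pointwise} with $n=r$. If $c_1$ is small, we obtain
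\begin{equation}\label{rankone}
\iota([Z_{21}\bv_i]_t\mid[\sJ_iZ]_t)\gtrsim\eta_i'/r+c_0t.
\end{equation}

The vectors $\bv_1,\dots,\bv_r$ generically form a basis, so we can write $\sP_0Z=\sum_i\beta_i\bv_i$. Applying \eqref{Pformula} to $u(\by_i)Zu(-\by_i)$ and $\by_0-\by_i$ shows that
\[
\sP_0Z+|\by_0-\by_i|^2(Z_{21}\bv_i)\bv_i
\]
is a linear function of $\sJ_iZ$ with bounded coefficients. Hence $[\sJ_iZ]_t$ controls $[\beta_j]_t$ for $j\ne i$, and together with $[\beta_i]_t$ it controls $[Z_{21}\bv_i]_t$. Therefore, by \eqref{rankone} and \eqref{tight},
\[
\eta_0\gtrsim\sum_{i=1}^r\iota([\beta_i]_t\mid[\beta_j]_t,\ j<i)\gtrsim\sum_{i=1}^r\iota([Z_{21}\bv_i]_t\mid[\sJ_iZ]_t)\gtrsim\theta d_t+rc_0t-O(c_1t).
\]
This contradicts \eqref{tight} if $c_1$ is small.
\end{proof}

\subsection{The dimension of the walk}

We assume \eqref{nondiv} from now on. For each integer $R\ge0$, choose a maximal $b^{-R}$-separated set of centres in $\cX$. Partition $\cX$ by assigning each point to a nearest centre, and let $\cQ_R(\Lambda)$ be the cell containing $\Lambda$. A ball of radius $O(b^{-R})$ meets $O(1)$ cells. Put
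\[
I_n(R)=\iota(\cQ_R(\Lambda_n)).
\]
We call $\alpha>0$ \emph{attainable} if there are $C,c>0$ such that
\[
\bP(I_n(R)<\alpha R)\le b^{-cR}\qquad(R\ge C\ell,\ CR\le n\le N).
\]

\begin{lem}\label{initial}
Some $\alpha>0$ is attainable.
\end{lem}

\begin{proof}
It suffices to show that $\bP(\Lambda_n\in B)\le b^{-cR}$ for every closed ball $B$ of radius $b^{-R}$, when $R\ge C\ell$ is a multiple of $\ell$ and $2R\le n\le N$. Let $t$ be the largest multiple of $\ell$ with $(r+2)^2t\le R$. Let $\Lambda_n'$ be obtained from $\Lambda_n$ by resampling the digits in positions $n-t+1,\dots,n$. By Cauchy--Schwarz,
\[
\bP(\Lambda_n\in B)^2\le\bP(\Lambda_n,\Lambda_n'\in B).
\]
We have $\Lambda_n'=u(\bp)\Lambda_n$ with $\bp\in\bZ^r$ and $|\bp|\ll b^t$. Outside a negligible event, $\bp\ne0$ and $\sys(\Lambda_n)\ge b^{-t}$. Then $\Lambda_n$ has a basis of vectors of length $O(b^{rt})$. As the determinant is $\pm1$, one of these vectors $\bw$ has $|w_{r+1}|\gg b^{-r^2t}$.

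If both lattices lie in $B$, then $u(\bp)\Lambda_n=g\Lambda_n$ with $\dist(g,1)\le2b^{-R}$. So $\Lambda_n$ contains
\[
\bw'=g^{-1}u(\bp)\bw-\bw=w_{r+1}(\bp,0)+O(b^{(r+1)t-R}).
\]
This vector is non-zero, and $|a_{-R}\bw'|\ll b^{(r+1)t-R/(r+1)}\le b^{-t}$. By \eqref{step}, it follows that $\sys(\Lambda_{n-R})\ll b^{-t}$. This is a negligible event.
\end{proof}

\begin{lem}\label{high}
Every $\alpha\in(0,D)$ is attainable.
\end{lem}

\begin{proof}
Fix a small $\sigma>0$, and let $\alpha\in[\sigma,D-\sigma]$ be attainable. We show that $\alpha+\theta^2c_1/60$ is attainable, where $c_1$ comes from Lemma \ref{linear}(b). By Lemma \ref{initial}, this suffices.

Let $R/\ell$ and $n/R$ be large, let $t$ be the largest multiple of $\ell$ with $10t\le R$, and suppose $n+2t\le N$. Put $\Delta_n(S)=I_n(S)-\alpha S$. Outside a negligible event,
\begin{equation}\label{nonneg}
\Delta_n(S)\ge0,\qquad\Delta_{n+t}(S)\ge0\qquad(R-t\le S\le R+2t).
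\end{equation}

Let $Q=\cQ_{R-t}(\Lambda_n)$, with centre $\Lambda_Q$. Write $\Lambda_n=\exp(Z)\Lambda_Q$, where $Z\in\fg$ is a function of $\Lambda_n$ and $|Z|\ll b^{t-R}$. By \eqref{nondiv}, outside a negligible event the injectivity radius at $\Lambda_n$ is at least $b^{-t}$, which far exceeds the diameter of $Q$. Hence
\[
I_n(S)\approx\iota(Q,[Z]_S)\qquad(R-t\le S\le R+2t).
\]
Let $\by$ be as in \eqref{step}. For $S\in\{R-t,R,R+t\}$, apply Lemma \ref{linear} to the law of $Z$ conditioned on $(Q,[Z]_S)$ and rescaled to the unit cube. This yields random variables
\begin{align*}
d_s(S)&\approx I_n(S+s)-I_n(S),\\
\eta(S)&\approx\iota([\sP_\by Z]_{S+t}\mid\by,Q,[Z]_S),\\
\eta'(S)&\approx\iota([Z]_{S+t}\mid\by,Q,[Z]_S,[\sJ_\by Z]_{S+t}).
\end{align*}

Let $S\in\{R,R+t\}$. We claim that $(\by,\cQ_S(\Lambda_{n+t}))$ controls
\[
(Q,[Z]_{S-t},[\sJ_\by Z]_S,[\sP_\by Z]_{S+t}).
\]
Suppose that $a_tu(\by)$ maps two values $\Lambda,\tilde\Lambda$ of $\Lambda_n$ into the same cell. Then $\tilde\Lambda=\exp(U)\Lambda$, where $a_tu(\by)Uu(-\by)a_{-t}=O(b^{-S})$. That is,
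\[
|U|\ll b^{t-S},\qquad|\sJ_\by U|\ll b^{-S},\qquad|\sP_\by U|\ll b^{-S-t}.
\]
This leaves $O(1)$ possibilities for $Q$. If $\Lambda$ and $\tilde\Lambda$ have the same $Q$, then the Baker--Campbell--Hausdorff formula gives $\tilde Z-Z=U+O(b^{2t-2R})$. The error is $O(b^{-S-t})$, and the claim follows.

By the claim and the chain rule,
\begin{align*}
I_{n+t}(S)&\gtrsim\iota(Q,[Z]_{S-t},[\sJ_\by Z]_S\mid\by)+\iota([\sP_\by Z]_{S+t}\mid\by,Q,[Z]_{S-t},[\sJ_\by Z]_S)\\
&\gtrsim I_n(S)-\eta'(S-t)+\eta(S).
\end{align*}
We rewrite this as
\begin{equation}\label{heat}
\begin{split}
\Delta_{n+t}(S)\gtrsim{}&\theta\Delta_n(S-t)+(1-2\theta)\Delta_n(S)+\theta\Delta_n(S+t)\\
&+\big(\theta d_t(S-t)-\eta'(S-t)\big)+\big(\eta(S)-\theta d_t(S)\big).
\end{split}
\end{equation}
All five terms are $\gtrsim0$, by \eqref{nonneg} and Lemma \ref{linear}(a). Put
\[
\Xi=\Delta_n(R)+\Delta_n(R+t)+\big(\eta(R)-\eta'(R)\big).
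\]
Adding the two cases of \eqref{heat} gives $\Delta_{n+t}(R)+\Delta_{n+t}(R+t)\gtrsim\theta\Xi$. Now apply \eqref{heat} with $n+t$ in place of $n$, and with $S=R$. As $1-2\theta\ge\theta$, we get
\[
\Delta_{n+2t}(R)\gtrsim\theta^2\Xi.
\]

Finally, $d_s(R)\approx\alpha s+\Delta_n(R+s)-\Delta_n(R)$, and the three terms of $\Xi$ are $\gtrsim0$. So, outside a negligible event, $\Xi<c_1t/2$ implies \eqref{nogain}, which is itself negligible. Thus $\Delta_{n+2t}(R)\ge\theta^2c_1t/3\ge\theta^2c_1R/60$ outside a negligible event.
\end{proof}

\subsection{Proof of Theorem \ref{walkthm}}

We may assume that $\int F=0$ and $\Lip F=1$. Fix a small $\sigma>0$, and let $C$ witness that $D-\sigma$ is attainable. Let $R=\lfloor N/(C+1)\rfloor$, let $t$ be the largest multiple of $\ell$ with $2t\le R$, and put $n=N-t$. With $\by$ as in \eqref{step}, we have
\[
\bE F(z_N)=\bE F_t(z_n),\qquad\text{where}\qquad F_t(z)=\bE F(a_tu(\by)z).
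\]
Note that $\Lip{F_t}\ll b^t$. If $\by'$ is an independent copy of $\by$, then $|\by-\by'|\ge b^{-t/2}$ outside an event of probability $O(b^{2\ell-\kappa t/2})$. So, if $N/\ell$ is large, Theorem \ref{gap}(a) gives
\[
\int F_t^2=\bE\int F\cdot\big(F\circ u(b^t(\by-\by'))\big)\ll b^{-2c_2R},
\]
where $c_2>0$ does not depend on $\sigma$.

Restrict the law of $z_n$ to the event that $I_n(R)\ge(D-\sigma)R$ and the injectivity radius at $\Lambda_n$ is at least $b^{-R/2}$. This discards a mass of $O(b^{-cR})$. What remains gives mass $O(b^{-(D-\sigma)R})$ to each ball of radius $b^{-R}$. Its convolution with the uniform probability measure on the ball of radius $b^{-R}$ in $G$ therefore has density $O(q^{r+1}b^{\sigma R})$ on $\cX(q)$. Hence
\[
\bE F_t(z_n)\ll b^{-cR}+b^{t-R}+q^{r+1}b^{\sigma R-c_2R}.
\]
Choosing $\sigma\le c_2/2$ completes the proof. \qed

\section{Unequal and degenerate weights}\label{weights}

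Let $\bx$ be a random point of $[0,1]^k$, and let $\bt\in[0,\infty)^r$. We call $(\bx,\bt)$ \emph{$(\kappa,\ell)$-admissible} if one of the following holds.
\begin{enumerate}[(A)]
\item We have $r=k$ and $t_1=\dots=t_k$, and $\bx$ is a $(\kappa,\ell)$-source.
\item The coordinates of $\bx$ are independent $(\kappa,\ell)$-sources in $[0,1]$.
\end{enumerate}
Let $n_1,\dots,n_r\ge0$ be multiples of $\ell$, all equal in case (A). By Lemma \ref{sources}(b), deleting the first $n_i$ digits of $x_i$ for each $i\le r$ turns $\bx'$ into a $(\kappa/2,\ell)$-source, independent of the deleted digits.

\begin{lem}\label{simplex}
If $(\bx,\bt)$ is $(\kappa,\ell)$-admissible and $t_0\le b^{2\ell}$, then
\[
\bP\big(\sys(g_\bt u(\bx')\bZ^{r+1})<b^{-s}\big)\le b^{C\ell-\kappa s/2}\qquad(s\ge0).
\]
\end{lem}

\begin{proof}
We may assume that $s/\ell$ is large. A short vector yields an integer $j\in[0,t_0-s]$ and a rational point $\bp/n$ with
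\[
b^j\le n<b^{j+1},\qquad|x_i-p_i/n|<b^{-t_i-j-s}\quad(1\le i\le r).
\]
Fix $j$, and let $n_i$ be the largest multiple of $\ell$ with $n_i\le t_i+j$. Conditioning on the first $n_i$ digits of each $x_i$ confines $\bx'$ to a box of volume at most
\[
b^{r\ell-t_0-rj}\le b^{r\ell-s-(r+1)j}.
\]
The point $\bp/n$ lies in the concentric box with three times the side lengths. A non-degenerate simplex whose vertices have denominators below $b^{j+1}$ has volume $\gg b^{-(r+1)j}$. So all candidates for $\bp/n$ lie on one hyperplane. After rescaling the box to the unit cube, $\bx'$ must lie within $O(b^{-s})$ of this hyperplane. Apply Lemma \ref{sources}(a) and sum over $j$.
\end{proof}

\begin{thm}\label{equi}
Fix $\kappa,\delta\in(0,1)$. There are $C,c>0$ such that the following holds for large $\ell$. Let $(\bx,\bt)$ be $(\kappa,\ell)$-admissible, with $C\ell\le t_0\le b^\ell$ and $t_i\ge\delta t_0$ for all $i$. Then every $F:\cY(q)\to\bR$ satisfies
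\[
\bE F(z_\bt(\bx))-\int F\ll q^{r+1}b^{-ct_0}\Lip F.
\]
\end{thm}

\begin{proof}
\emph{Functions that do not depend on $\chi$.} We can change $\bt$ by $O(\ell)$, preserving admissibility, so that each $t_0+t_i$ is a multiple of $\ell$. This multiplies $\Lip F$ by $b^{O(\ell)}$, which is harmless. Let $N$ be the largest multiple of $\ell$ with $2N\le\delta t_0$. Put $n_i=t_0+t_i-N$, and define $\bt^\circ\in[0,\infty)^r$ by $g_\bt=a_Ng_{\bt^\circ}$.

Write $x_i=x_i^\circ+b^{-n_i}y_i$ for $i\le r$, where $x_i^\circ$ is the truncation of $x_i$ to $n_i$ digits. Then $\by$ is a $(\kappa/2,\ell)$-source, independent of $z_0=g_{\bt^\circ}u(\bx^\circ)\Gamma_0(q)$. For multiples $n$ of $\ell$ we have
\[
a_ng_{\bt^\circ}u(\bx')\Gamma_0(q)=u(T^n\by)z_n,\qquad\text{where}\qquad z_n=a_nu(\by|_n)z_0.
\]
Lemma \ref{simplex} therefore gives \eqref{nondiv}, with $\kappa/2$ in place of $\kappa$. Condition on $T^N\by$, and apply Theorem \ref{walkthm} to $F\circ u(T^N\by)$. This proves the theorem for functions on $\cX(q)$, with an exponent $c_3\in(0,1)$, say.

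\emph{The general case.} We may suppose that $r<k$, so that we are in case (B), and that $\Lip F=1$. Let $B=b^{c_4t_0}$, where $c_4>0$ is small. Average $F(z+\lambda)$ over $\lambda$ against a Schwartz probability density with compactly supported Fourier transform, dilated to scale $1/B$. This changes $F$ by $O(1/B)$, and turns it into a finite Fourier series
\[
\sum_{\substack{\bw_1,\dots,\bw_{k-r}\in\Lambda\\|\bw_j|\le B}}F_{\bw_1,\dots,\bw_{k-r}}(\Lambda,\Lambda')\,e\Big(\sum_j\chi_j(\bw_j)\Big),
\]
whose coefficients are bounded by $1$. The constant term is the mean of $F$ over $\chi$, and the first part applies to it. By Lemma \ref{simplex}, we may discard the event that $\sys(\Lambda)<1/B$. There are then $B^{O(1)}$ other terms.

In these terms we average over $\bx''$, which is independent of $(\Lambda,\Lambda')$. Choose a multiple $n$ of $\ell$ such that $s=t_0-n$ is $c_3t_0/2+O(\ell)$. Put
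\[
f_j(\xi)=|\bE\,e(b^s\xi\,T^nx_{r+j})|\qquad(\xi\in\bR).
\]
Since $\chi_j(\bw)=b^{t_0}w_{r+1}x_{r+j}$ and the blocks of $x_{r+j}$ are independent, the average of $e(\chi_j(\bw))$ over $x_{r+j}$ has absolute value at most $f_j(w_{r+1})$. The average of each non-constant term is therefore bounded by
\[
\Phi(\Lambda)=\max_j\sup_{\bw\in\Lambda\setminus\{0\}}\omega(\bw/B)f_j(w_{r+1}),
\]
where $\omega$ is a fixed Lipschitz cutoff that equals $1$ on the unit ball and vanishes outside the ball of radius $2$.

The function $f_j$ is $O(b^s)$-Lipschitz, so $\Lip\Phi\ll Bb^s$. Let $y,y'$ be independent copies of $T^nx_{r+j}$. Majorising $[-2B,2B]$ by a Fej\'er kernel and using Lemma \ref{sources}(a), we find that
\[
\int_{-2B}^{2B}f_j^2\ll B\,\bP(|y-y'|\le b^{-s})\ll Bb^{2\ell-\kappa s}.
\]
Siegel's formula now gives $\int\Phi\ll B^{r+1}b^{\ell-\kappa s/2}$. By the first part,
\[
\bE\Phi(\Lambda)\ll B^{r+1}b^{\ell-\kappa s/2}+Bb^{s-c_3t_0}.
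\]
If $c_4$ is small and $t_0/\ell$ is large, this is still $O(b^{-ct_0})$ after multiplying by the number of terms.
\end{proof}

\section{Large deviations along Hecke paths}\label{hecke}

A point $z=(\Lambda,\Lambda',\chi)$ of $\cY(b^m)$ determines a chain
\[
\Lambda=\Lambda_0\supset\Lambda_1\supset\dots\supset\Lambda_m=\Lambda'
\]
whose successive quotients are cyclic of order $b$. Let $\phi_i(z)\in\cY$ be the pair $(\Lambda_i,\chi|_{\Lambda_i})$, dilated to have covolume one. The map $\phi_i$ commutes with $G$ and preserves the natural measures. Since $b^{-i/(r+1)}a_i=\diag(1,\dots,1,b^{-i})$, we have
\begin{equation}\label{rows}
z_\bt(T^i\bx)=a_i\phi_i(z_\bt(\bx))\qquad(0\le i\le m),
\end{equation}
where $z_\bt$ has level $1$ on the left and level $b^m$ on the right.

\begin{thm}\label{chernoff}
There are $c_*\in(0,1)$ and $C>0$ such that if $F_0,\dots,F_{m-1}:\cY\to[-c_*,c_*]$ are measurable with mean zero, then
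\[
\int_{\cY(b^m)}\exp\Big(\sum_{i<m}F_i\circ\phi_i\Big)\le\exp\Big(C\sum_{i<m}\int F_i^2\Big).
\]
\end{thm}

Let $\zeta_i\in\cY(b)$ be the triple $(\Lambda_i,\Lambda_{i+1},\chi|_{\Lambda_i})$, suitably dilated. If $\Lambda_i/\Lambda_{i+2}$ is cyclic, then it is generated by any vector that generates $\Lambda_i/\Lambda_{i+1}$. It follows that $\Lambda_0/\Lambda_m$ is cyclic if and only if each $\Lambda_i/\Lambda_{i+2}$ is cyclic. The number of permissible $\Lambda_{i+2}$ is the same for every pair $(\Lambda_i,\Lambda_{i+1})$. Hence $\zeta_0,\dots,\zeta_{m-1}$ is a stationary Markov chain. Let $P$ be its transition operator on $L^2(\cY(b))$, which does not depend on $m$.

\begin{lem}\label{markovgap}
Some power $P^n$ has norm at most $1/2$ on the mean-zero functions.
\end{lem}

\begin{proof}
The operator $P$ preserves $L^2(\cX(b))$ and its orthogonal complement. On $L^2(\cX(b))$, the operator $P^n$ is the Hecke operator of Theorem \ref{gap}(b). So let $f$ and $g$ lie in the complement, and expand them as Fourier series in $\chi$. Then
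\[
|\langle P^nf,g\rangle|\le\bE\sum_{W\in\Lambda_n^{k-r}\setminus\{0\}}|f_W(\Lambda_n,\Lambda_{n+1})|\,|g_W(\Lambda_0,\Lambda_1)|.
\]
Fix a prime $p\mid b$, and put $j=\lfloor n/2\rfloor$. Let $v_i$ be the largest integer such that $W\in p^{v_i}\Lambda_i^{k-r}$. We split the sum according to whether $v_0-v_n\ge j$.

First fix $(\Lambda_n,\Lambda_{n+1})$ and $W$. Some component $\bw$ of $p^{-v_n}W$ lies outside $p\Lambda_n$. If $v_0-v_n\ge j$, then $p^{-j}\bw\in\Lambda_0$, which prescribes the subgroup of order $p^j$ in $\Lambda_0/\Lambda_n$. Given $\Lambda_n$, that subgroup is uniformly distributed among at least $p^j$ possibilities. Conditioning on $\Lambda_{n+1}$, which takes $O(1)$ equally likely values, costs a bounded factor. So this case has conditional probability $O(p^{-j})$.

Next fix $(\Lambda_0,\Lambda_1)$ and $W\in\Lambda_0^{k-r}\setminus\{0\}$. Some component $\bw$ of $p^{-v_0}W$ lies outside $p\Lambda_0$. If $W\in\Lambda_n^{k-r}$ and $v_0-v_n<j$, then $p^j\bw\in\Lambda_n$. So the image of $\bw$ in $\Lambda_0/\Lambda_n\cong\bZ/b^n\bZ$ is divisible by $p^j$. For a uniformly random homomorphism $\Lambda_0\to\bZ/b^n\bZ$, this has probability $p^{-j}$. Conditioning on surjectivity and on $\Lambda_1$ costs a bounded factor. So this case also has conditional probability $O(p^{-j})$.

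We apply Cauchy--Schwarz to each part, attaching the indicator of the first case to $f$ and that of the second to $g$. By Parseval's identity, $|\langle P^nf,g\rangle|\ll p^{-j/2}\|f\|_2\|g\|_2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{chernoff}]
We use a standard operator argument, compare \cite{LP}. Take $n$ from Lemma \ref{markovgap}, and let $c_*=1/(4n)$. Split the indices $i$ into residue classes modulo $n$, and apply H\"older's inequality. It then suffices to prove that
\[
\langle1,e^{f_1}P^ne^{f_2}\cdots P^ne^{f_s}1\rangle\le\prod_{j\le s}(1+9\|f_j\|_2^2)
\]
for mean-zero functions $f_j:\cY(b)\to[-1/4,1/4]$.

Let $S$ be the operator that fixes constants and multiplies mean-zero functions by $2^{-1/2}$. Then $P^n=SUS$ with $\|U\|\le1$, so the left hand side is at most $\prod_j\|Se^{f_j}S\|$. Each operator $Se^fS$ is positive and self-adjoint. Let $g$ be a real unit vector, with mean-zero part $g_1$. Since $|e^f-1|\le2|f|\le1/2$ and $\int(e^f-1)\le\|f\|_2^2$, we have
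\[
\int e^f(Sg)^2\le1-\tfrac12\|g_1\|_2^2+\|f\|_2^2+2\sqrt2\,\|f\|_2\|g_1\|_2+\tfrac14\|g_1\|_2^2\le1+9\|f\|_2^2.\qedhere
\]
\end{proof}

\section{The transference principle}\label{transfer}

In this section we prove Theorem \ref{TP}. We say that we are in case (A) if $r=k$ and $v_1=\dots=v_k$, and in case (B) otherwise. Take $\kappa$ and $\cT_L$ from Lemma \ref{typical}, with \eqref{typA} in case (A) and \eqref{typB} in case (B).

Let $M$ be a large power of two, to be fixed in terms of $\kappa$ and $\delta$. For $\ell$ a large power of two, put
\[
m=\Big\lfloor\frac{\kappa\ell}{8(k+3)}\Big\rfloor,\qquad L=\ell-m,\qquad\eps_\ell=\frac{H_\ell}{\ell}-\frac{H_{8M\ell}}{8M\ell}+\frac1\ell.
\]
Along the powers of two, $H_\ell/\ell$ is non-negative and non-increasing. Telescoping therefore gives
\begin{equation}\label{telescope}
\sum_{j}\eps_{2^j}<\infty.
\end{equation}
Let $\cG_\ell$ be the event that $\bd_{s\ell+1}\cdots\bd_{s\ell+L}\in\cT_L$ for $1\le s<8M$. By \eqref{eventually}, almost every $\bx$ lies in $\cG_\ell$ for all large $\ell$.

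\subsection{The estimate at one scale}

\begin{lem}\label{key}
If $M$ is large enough, then the following holds for all large $\ell$. Let $\bt$ be a multiple of $\bv$ with $M\ell\le t_0<2M\ell$. Let $F:\cY\to[-1,1]$ have mean zero, with $\Lip F\le b^{2\ell}$. Then
\[
\bE_\mu\Big|\bE_\mu\big(1_{\cG_\ell}(\bx)F(z_\bt(\bx))\bigm|\bd_1,\dots,\bd_{\ell/2}\big)\Big|\ll\int F^2+\eps_\ell.
\]
\end{lem}

\begin{proof}
Let $\omega(\bx)=\pm1$ be the sign of the conditional expectation, and put
\[
\Psi(\bx)=c_*\sum_{i<m}\omega(T^i\bx)1_{\cG_\ell}(T^i\bx)F(z_\bt(T^i\bx)).
\]
By invariance, the quantity to be bounded is $(c_*m)^{-1}\int\Psi\dd\mu$.

Let $\Pi$ be the law of a random point whose first $8M$ blocks of length $\ell$ are independent, each distributed as under $\mu$, and whose later digits are independent and uniform. On the first $8M\ell$ digits, the relative entropy of $\mu$ with respect to $\Pi$ is $(8MH_\ell-H_{8M\ell})\log b$. By \eqref{continuity}, these digits determine $\Psi$ up to $O(1)$. The entropy inequality, which is a case of Jensen's inequality, gives
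\[
\int\Psi\dd\mu\le(8MH_\ell-H_{8M\ell})\log b+\log\int e^\Psi\dd\Pi+O(1).
\]
As $m\asymp\ell$, it remains to prove that
\begin{equation}\label{expmoment}
\int e^\Psi\dd\Pi\le\exp\Big(Cm\int F^2\Big)+2.
\end{equation}

Number the blocks from $0$. The \emph{type} of a block $w=w_1\cdots w_\ell$ is the set of $i<m$ such that $w_{i+1}\cdots w_{i+L}\in\cT_L$. If the type is non-empty, let $w^\circ$ be this subword for the least such $i$. To block number $s$, where $1\le s<8M$, we attach a \emph{label}. The probability of a label is its probability under $\mu$.
\begin{enumerate}[(A)]
\item The label is the type. A label of non-empty type is \emph{rare} if its probability is less than $b^{-\kappa\ell/4}$.
\item Let $j\in\{1,\dots,k\}$ be congruent to $s$ modulo $k$. The label is the type together with $\pi_jw$. A label of non-empty type is \emph{rare} if its probability is less than $b^{-\kappa\ell/4}(\pi_j\mu)[\pi_jw^\circ]$.
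\end{enumerate}
There are at most $2^m$ types, and at most $b^{km}$ ways to extend $\pi_jw^\circ$ to $\pi_jw$. So in both cases the rare labels of a block have total probability at most $2^mb^{km-\kappa\ell/4}$. Since $|\Psi|\le m$, the points with a rare label contribute at most
\[
8M(2e)^mb^{km-\kappa\ell/4}\le8Mb^{-\kappa\ell/8}\le1
\]
to \eqref{expmoment}. If some type is empty, then $\Psi=0$.

Now condition $\Pi$ on block $0$ and on all the labels, assuming that no type is empty and no label is rare. The blocks remain independent. We check that $(\bx,\bt)$ is admissible.

In case (A), suppose that $Q_w$ meets a given hyperplane. Then $Q_{w^\circ}$ meets a hyperplane determined by the digits of $w$ that precede $w^\circ$. By \eqref{typA}, the conditional probability of this is at most $b^{\kappa\ell/4+km-\kappa L}\le b^{-\kappa\ell/2}$. So $\bx$ is a $(\kappa/2,\ell)$-source.

In case (B), only the $j$th coordinate of block $s$ is still random. By \eqref{typB}, each of its values has conditional probability at most
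\[
\frac{\mu[w^\circ]}{b^{-\kappa\ell/4}(\pi_j\mu)[\pi_jw^\circ]}\le b^{\kappa\ell/4-\kappa L}\le b^{-\kappa\ell/2}.
\]
So the coordinates of $\bx$ are independent $(\kappa/(4k),k\ell)$-sources.

The conditioning also fixes the numbers $\gamma_i=c_*\omega(T^i\bx)1_{\cG_\ell}(T^i\bx)$ for $i<m$. By \eqref{rows}, we have $e^{\Psi(\bx)}=\Phi(z_\bt(\bx))$, where
\[
\Phi=\exp\Big(\sum_{i<m}\gamma_i\,F\circ a_i\circ\phi_i\Big)
\]
is a function on $\cY(b^m)$. We have $\Lip\Phi\le b^{O(\ell)}$, with an implied constant that does not depend on $M$. By Theorems \ref{equi} and \ref{chernoff}, the conditional expectation of $e^\Psi$ is at most
\[
\int\Phi+b^{O(\ell)-cM\ell}\le\exp\Big(Cm\int F^2\Big)+1,
\]
provided that $M$ is large. This proves \eqref{expmoment}.
\end{proof}

\subsection{Proof of Theorem \ref{TP}}

We take $c=1/(2M)$. We first prove an analogue of Kolmogorov's convergence theorem: if $f_\nu:\cY\to[-1,1]$ satisfy
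\[
\int f_\nu=0,\qquad\Lip{f_\nu}\ll b^{c\rho^\nu},\qquad\sum_\nu\int f_\nu^2<\infty,
\]
then $\sum_\nu f_\nu(z_{\rho^\nu\bv}(\bx))$ converges $\mu$-almost everywhere.

For large $\nu$, let $\ell_\nu$ be the power of two with $M\ell_\nu\le\rho^\nu<2M\ell_\nu$. Then $\Lip{f_\nu}\ll b^{\ell_\nu}$. It suffices to sum over a residue class of $\nu$, whose modulus is so large that $\ell_\nu$ grows by a factor of at least $16M$ at each step. Put
\[
X_\nu=1_{\cG_{\ell_\nu}}(\bx)\,f_\nu\big(z_{\rho^\nu\bv}(\bx|_{8M\ell_\nu})\big).
\]
By \eqref{continuity}, the truncation causes an error of $O(b^{-\ell_\nu})$. Almost surely the indicators are eventually $1$. So it suffices to show that $\sum X_\nu$ converges.

Let $\bar X_\nu$ be the conditional expectation of $X_\nu$ given the first $\ell_\nu/2$ digits. These digits determine all the earlier terms, so the $X_\nu-\bar X_\nu$ are martingale differences. Applying Lemma \ref{key} to $f_\nu$ and to $f_\nu^2-\int f_\nu^2$ gives
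\[
\bE_\mu|\bar X_\nu|+\bE_\mu X_\nu^2\ll\int f_\nu^2+\eps_{\ell_\nu}.
\]
By \eqref{telescope}, the right hand side is summable. So $\sum\bar X_\nu$ converges absolutely almost surely, and $\sum(X_\nu-\bar X_\nu)$ is an $L^2$-bounded martingale. This proves the assertion.

Now let $F_\nu$ be as in Theorem \ref{TP}, and put $p_\nu=\int F_\nu$. Note that $\int(F_\nu-p_\nu)^2\le p_\nu$. If $\sum p_\nu<\infty$, take $f_\nu=F_\nu-p_\nu$. Otherwise, take
\[
f_\nu=\frac{F_\nu-p_\nu}{1+p_1+\dots+p_\nu}
\]
and apply Kronecker's lemma. \qed

\section{Completing the proofs}\label{final}

For $f:\bR^{r+1}\times\bT^{k-r}\to[0,1]$, define $f^*:\cY\to[0,1]$ by
\[
f^*(\Lambda,\chi)=\sup_{\bw\in\Lambda\setminus\{0\}}f(\bw,\chi(\bw)).
\]

\begin{lem}\label{targets}
Let $B\ge1$, and suppose that $f$ is $B$-Lipschitz and vanishes for $|\bw|>B$. Then $\Lip{f^*}\ll B^2$ and $\int f^*\le\int f$. If $r=k$, then
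\[
\int f^*\gg\min\{1,\vol\{f=1\}\}.
\]
\end{lem}

\begin{proof}
The first bound follows from the definition. The second follows from Siegel's formula, since $\chi(\bw)$ is uniformly distributed for $\bw\ne0$.

For the third, let $\Omega=\{f=1\}$ have volume $V>0$. As $\Omega$ is bounded, $\vol(\Omega\cap a_s\Omega)\to0$ as $s\to\infty$. So for any $n$ there are $n$ sets $a_s\Omega$ whose union has volume at least $nV/2$. Take $n=\lceil C/V\rceil$ with $C$ large. By Theorem \ref{random}, a random lattice has a non-zero point in this union with probability at least $1/2$. By invariance, it has one in $\Omega$ with probability at least $1/(2n)$.
\end{proof}

For $\btau\in\bZ_{\ge0}^k$, we write $\tau_0=\tau_1+\dots+\tau_k$.

\subsection{Proof of Theorem \ref{convergence}}

For $n\in\bN$, let $A(n,\btau)$ be the set of $\bx$ for which some $q\in\bN$ satisfies
\[
q\le b^{n+1},\qquad\|qx_i\|\le b^{-\tau_i}\quad(1\le i\le k).
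\]
We first construct a family of pairs $(n,\btau)$, with $n$ large and
\begin{equation}\label{family}
\tau_0=n+O(\log n),\qquad\sum_{(n,\btau)}b^{n-\tau_0}<\infty,
\end{equation}
such that each point of $W_k(\psi)$, or of $W_k^\times(\psi)$, lies in infinitely many of the sets $A(n,\btau)$.

In the Khinchin case, we may enlarge $\psi$ so that $\psi(q)\ge(q\log^2q)^{-1/k}$ for large $q$. For each $n$ we take the single vector with $\tau_i=\lfloor-\log_b\psi(b^n)\rfloor$ for all $i$. In the Gallagher case, we may enlarge $\psi$ so that $\psi(q)\ge(q\log^{k+1}q)^{-1}$ for large $q$. We take all $\btau$ with $\tau_0=\lfloor-\log_b\psi(b^n)\rfloor-k$, of which there are $O(n^{k-1})$. In both cases, a solution $q\in[b^n,b^{n+1})$ puts $\bx$ in some $A(n,\btau)$, and \eqref{family} follows from Cauchy condensation.

We give the rest of the argument in the Gallagher case. Let $c(\delta)$ be a constant for which Theorem \ref{TP} holds for every $r$ and every ordering of the coordinates. Put
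\[
\delta_1=\frac1{2k},\qquad\delta_{j+1}=\eps\min\{\delta_j,c(\delta_j/2)\}\quad(1\le j\le k),
\]
where $\eps>0$ is small in terms of $k$. For each pair $(n,\btau)$, the largest $\tau_i$ is at least $\delta_1n$. So one of the $k$ intervals $[\delta_{j+1}n,\delta_jn)$ contains none of $\tau_1,\dots,\tau_k$. After reordering the coordinates, there is therefore some $r\ge1$ with
\[
\tau_1,\dots,\tau_r\ge\delta_jn,\qquad\tau_{r+1},\dots,\tau_k<\delta_{j+1}n.
\]
Put $\rho=1+\delta_{j+1}$, and define $\nu$ by $\rho^\nu\le n<\rho^{\nu+1}$. Fix a finite $\delta_{j+1}$-dense set of vectors $\bv\in[\delta_j/2,1]^r$ with sum $1$. For one of them, the vector $\bt=\rho^\nu\bv$ satisfies
\[
t_i=\tau_i+O(\delta_{j+1}\rho^\nu)\quad(1\le i\le r),\qquad t_0=n+O(\delta_{j+1}\rho^\nu).
\]
As $n$ is large, the implied constants here depend only on $k$. There are finitely many choices of $j$, $r$, $\bv$ and the ordering, so we may treat the pairs belonging to one choice at a time.

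If $\bx\in A(n,\btau)$ and $z_\bt(\bx)=(\Lambda,\chi)$, then some non-zero $\bw\in\Lambda$ satisfies
\[
|w_i|\le b^{t_i-\tau_i}\quad(i\le r),\qquad|w_{r+1}|\le b^{n+1-t_0},\qquad\|\chi_i(\bw)\|\le b^{-\tau_{r+i}}\quad(i\le k-r).
\]
These conditions define a box of volume $O(b^{n-\tau_0})$, whose sides all have length $b^{O(\delta_{j+1}\rho^\nu)}$. Take a bump function that equals $1$ on the box and is supported on its double. Let $f_\nu$ be the maximum of these bump functions over the finitely many pairs with the given $\nu$, or zero if there are none. By Lemma \ref{targets} and \eqref{family},
\[
\Lip{f_\nu^*}\ll b^{O(\delta_{j+1}\rho^\nu)}\le b^{c(\delta_j/2)\rho^\nu},\qquad\sum_\nu\int f_\nu^*<\infty.
\]
By Theorem \ref{TP}, almost every $\bx$ has $f_\nu^*(z_{\rho^\nu\bv}(\bx))=1$ for only finitely many $\nu$. So almost every $\bx$ lies in only finitely many of the sets $A(n,\btau)$.

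In the Khinchin case, the same argument applies with $j=1$, $r=k$ and $\bv=(1/k,\dots,1/k)$. For these parameters, Theorem \ref{TP} needs only non-degeneracy. \qed

\subsection{Proof of Theorem \ref{divergence}}

Let $r=k$ and $\bv=(1/k,\dots,1/k)$. Take $c\in(0,1)$ from Theorem \ref{TP}, and let $\gamma=\eps c$, where $\eps>0$ is small in terms of $k$. Again we construct a family of pairs $(n,\btau)$.

In the Khinchin case, for each $n$ we take the single vector with
\[
\tau_i=\max\{\lceil-\log_b\psi(b^n)\rceil,\lceil n/k\rceil\}\qquad(1\le i\le k).
\]
In the Gallagher case, we take all $\btau$ with
\[
\tau_0=\max\{\lceil-\log_b\psi(b^n)\rceil,n\},\qquad|\tau_i-\tau_0/k|\le\gamma n\quad(1\le i\le k).
\]
There are $\asymp n^{k-1}$ of these for large $n$. In both cases, Cauchy condensation gives
\begin{equation}\label{diverges}
\sum_{(n,\btau)}b^{n-\tau_0}=\infty.
\end{equation}
The pairs with $\tau_0>n+\sqrt n$ contribute a finite amount, and we discard them.

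The boxes
\[
\Omega(n,\btau)=\prod_{i\le k}(b^{-\tau_i-1},b^{-\tau_i})\times(b^{n-1},b^n)
\]
are pairwise disjoint and have volume $\asymp b^{n-\tau_0}$. As $\psi$ is non-increasing, a point of $u(\bx)\bZ^{k+1}$ in $\Omega(n,\btau)$ gives a solution $q\in(b^{n-1},b^n)$ of the inequality defining $W_k(\psi)$ or $W_k^\times(\psi)$.

Let $\rho=1+\gamma$. If $\rho^\nu\le n<\rho^{\nu+1}$ and $\nu$ is large, then the sides of $g_{\rho^\nu\bv}\Omega(n,\btau)$ have length $b^{O(\gamma\rho^\nu)}$, where the implied constant depends only on $k$. Take a bump function that is supported on this box and equals $1$ on the concentric box with half the side lengths. Let $f_\nu$ be the maximum of these bump functions, or zero if there are none. By Lemma \ref{targets},
\[
\Lip{f_\nu^*}\ll b^{c\rho^\nu},\qquad\int f_\nu^*\gg\min\Big\{1,\sum_{\substack{(n,\btau)\\\rho^\nu\le n<\rho^{\nu+1}}}b^{n-\tau_0}\Big\}.
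\]
By \eqref{diverges}, we have $\sum_\nu\int f_\nu^*=\infty$. Theorem \ref{TP} now shows that, for almost every $\bx$, we have $f_\nu^*(z_{\rho^\nu\bv}(\bx))>0$ for infinitely many $\nu$. This gives infinitely many solutions. \qed

\appendix

\section{More about the entropy hypotheses}\label{appendix}

Here we prove Lemma \ref{typical}. Extend the digits to a stationary ergodic sequence $(\bd_n)_{n\in\bZ}$. We call $\omega=(\bd_n)_{n\le0}$ the \emph{past}, and we keep the notation $\bx=\sum_{n\ge1}\bd_nb^{-n}$. By Birkhoff's theorem, an integrable function $f$ almost surely satisfies
\begin{equation}\label{birkhoff}
\sum_{s\le n<s+L}f\circ T^n=L\int f\dd\mu+o(L)\qquad(L\to\infty),
\end{equation}
uniformly for $0\le s\le AL$.

\subsection{Strongly non-degenerate measures}

Let $f_n$ be the information in $\bd_1$, conditioned on the preceding $n$ digits. As in the proof of the Shannon--McMillan--Breiman theorem, $\sup_nf_n$ is integrable, and $f_n$ converges almost surely to a function of mean $h(\mu)$. Apply \eqref{birkhoff} to $\inf_{n\ge n_0}f_n$ and $\sup_{n\ge n_0}f_n$, and let $n_0\to\infty$. We find that almost surely
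\[
\mu[\bd_{s+1}\cdots\bd_{s+L}]=b^{-h(\mu)L+o(L)},
\]
uniformly for $0\le s\le AL$. The same holds for each $\pi_j\mu$. So we may take any $\kappa\in(0,1)$ with $\kappa<\min_j(h(\mu)-h(\pi_j\mu))$, and let $\cT_L$ be the set of words that satisfy \eqref{typB}.

\subsection{Non-degenerate measures}

Let $\mu_\omega$ be the law of $(\bd_n)_{n\ge1}$ given the past. Under this law, the smallest affine subspace that almost surely contains $\bx$ is parallel to a linear subspace $V(\omega)$. Conditioning on one more digit shows that $V\circ T\subseteq V$ almost surely. By stationarity the dimensions agree, so $V\circ T=V$. By ergodicity, $V$ is almost surely constant. Let $v=\dim V$. We first prove the lemma for affine subspaces of dimension less than $v$ in place of hyperplanes. We then show that $v=k$.

\emph{Non-concentration.} Suppose that $v\ge1$. For almost every $\omega$, there are words $w^0,\dots,w^v$ of a common length $l$ and of positive $\mu_\omega$-measure, such that no affine subspace of dimension less than $v$ meets all of their cubes. Indeed, we may take long prefixes of $v+1$ typical sequences that code affinely independent points. By countability and martingale convergence, we can fix $l$, $w^0,\dots,w^v$, $n_0$ and $\gamma\in(0,1)$ such that the following event $\Omega$ has positive probability: for every $n\ge n_0$, the word $u=\bd_{1-n}\cdots\bd_0$ satisfies
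\begin{equation}\label{rich}
\mu[uw^j]\ge\gamma\mu[u]\qquad(0\le j\le v).
\end{equation}

Call a word $u$ \emph{rich} if it satisfies \eqref{rich}. Put $\beta=\mu(\Omega)/2$, and let $\cT_L$ be the set of words of length $L$ with at least $\beta L$ rich prefixes of length at most $L-l$. Applying \eqref{birkhoff} to $1_\Omega$ gives \eqref{eventually}.

Let $H$ be an affine subspace of dimension less than $v$. Given a rich prefix $u$, the cube obtained by appending $l$ more digits meets $H$ with conditional probability at most $1-\gamma$. A word in $\cT_L$ has at least $\beta L/l$ such prefixes whose lengths are congruent modulo $l$. Revealing the digits $l$ at a time, for each residue class, we obtain
\begin{equation}\label{slabs}
\sum_{w\in\cT_L:\ Q_w\cap H\ne\emptyset}\mu[w]\le l(1-\gamma)^{\beta L/l}\le b^{-\kappa L}
\end{equation}
for some $\kappa\in(0,1)$ and all large $L$.

\emph{The subspace $V$ is rational.} Let $\mathrm{pr}$ be the orthogonal projection onto $V^\perp$. The cube $[\mathrm{pr}\,\bx]_n$ is a function of the past, and it is determined up to $O(1)$ possibilities by $\bd_1,\dots,\bd_n$. The mutual information between these digits and the past is $H_n-nh(\mu)=o(n)$. Hence
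\begin{equation}\label{zero}
[\mathrm{pr}\,\bx]_n\text{ has entropy }o(n).
\end{equation}

We may assume that $v\ge1$. Put $n=3kL$. By \eqref{zero}, the pair $([\mathrm{pr}\,\bx]_{n+L},[\mathrm{pr}\,T^L\bx]_n)$ has entropy $o(L)$. Also $\bd_1\cdots\bd_L\in\cT_L$ with probability tending to $1$. So there is an event of probability $b^{-o(L)}$ on which the pair is constant and $\bd_1\cdots\bd_L\in\cT_L$. On this event, the integer vectors
\[
\sum_{j\le L}\bd_jb^{L-j}=b^L\bx-T^L\bx
\]
have differences within $O(b^{-n})$ of $V$. By \eqref{slabs}, they do not all lie in an affine subspace of dimension less than $v$. So there are $v$ linearly independent integer vectors of length $O(b^L)$ within $O(b^{-n})$ of $V$.

Their wedge product $W_L$ is a non-zero integer vector in $\bigwedge^v\bR^k$. It has length $O(b^{kL})$, and it lies within $O(b^{kL-n})$ of the line $\bigwedge^vV$. The parallelogram spanned by $W_L$ and $W_{L+1}$ thus has area $O(b^{2kL-n})=o(1)$. As these are integer vectors, they are parallel for large $L$. Their common direction must be $\bigwedge^vV$, so $V$ is rational.

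\emph{Conclusion.} If $v<k$, then $V^\perp$ contains a non-zero integer vector $\bxi$. By \eqref{zero}, the image of $\mu$ under $\bx\mapsto\bxi\cdot\bx$ has zero entropy, which contradicts non-degeneracy. So $v=k$, and \eqref{slabs} is \eqref{typA}. \qed

\begin{thebibliography}{99}

\bibitem{AG} G. Aggarwal and A. Gorodnik, \emph{Cone upgrade for effective equidistribution and weighted Khintchine--Schmidt theorem on fractals}, arXiv:2609.04953.

\bibitem{AM} J. S. Athreya and G. A. Margulis, \emph{Logarithm laws for unipotent flows, I}, J. Mod. Dyn. \textbf{3} (2009), 359--378.

\bibitem{BH} T. B\'enard and W. He, \emph{Multislicing and effective equidistribution for random walks on some homogeneous spaces}, arXiv:2409.03300.

\bibitem{BHZ1} T. B\'enard, W. He and H. Zhang, \emph{Khintchine dichotomy for self-similar measures}, arXiv:2409.08061.

\bibitem{BHZ2} T. B\'enard, W. He and H. Zhang, \emph{Khintchine dichotomy and Schmidt estimates for self-similar measures on $\bR^d$}, arXiv:2508.09076.

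\bibitem{Bou} J. Bourgain, \emph{The discretized sum-product and projection theorems}, J. Anal. Math. \textbf{112} (2010), 193--236.

\bibitem{BK} Y. Bugeaud and D. H. Kim, \emph{A new complexity function, repetitions in Sturmian words, and irrationality exponents of Sturmian numbers}, Trans. Amer. Math. Soc. \textbf{371} (2019), 3281--3308.

\bibitem{CY} S. Chow and H. Yu, \emph{Simultaneous and multiplicative Diophantine approximation on missing-digit fractals}, arXiv:2412.12070.

\bibitem{COU} L. Clozel, H. Oh and E. Ullmo, \emph{Hecke operators and equidistribution of Hecke points}, Invent. Math. \textbf{144} (2001), 327--351.

\bibitem{DFSU} T. Das, L. Fishman, D. Simmons and M. Urba\'nski, \emph{Extremality and dynamically defined measures, part I}, Selecta Math. \textbf{24} (2018), 2165--2206.

\bibitem{EFS} M. Einsiedler, L. Fishman and U. Shapira, \emph{Diophantine approximations on fractals}, Geom. Funct. Anal. \textbf{21} (2011), 14--35.

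\bibitem{EMV} J. S. Ellenberg, P. Michel and A. Venkatesh, \emph{Linnik's ergodic method and the distribution of integer points on spheres}, in: Automorphic representations and $L$-functions, Tata Inst. Fund. Res., 2013, 119--185.

\bibitem{Gal} P. Gallagher, \emph{Metric simultaneous Diophantine approximation}, J. London Math. Soc. \textbf{37} (1962), 387--390.

\bibitem{Gil} D. Gillman, \emph{A Chernoff bound for random walks on expander graphs}, SIAM J. Comput. \textbf{27} (1998), 1203--1220.

\bibitem{He} W. He, \emph{Orthogonal projections of discretized sets}, J. Fractal Geom. \textbf{7} (2020), 271--317.

\bibitem{KL} O. Khalil and M. Luethi, \emph{Random walks, spectral gaps, and Khintchine's theorem on fractals}, Invent. Math. \textbf{232} (2023), 713--831.

\bibitem{Khi} A. Khintchine, \emph{Zur metrischen Theorie der diophantischen Approximationen}, Math. Z. \textbf{24} (1926), 706--714.

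\bibitem{KM96} D. Kleinbock and G. A. Margulis, \emph{Bounded orbits of nonquasiunipotent flows on homogeneous spaces}, Amer. Math. Soc. Transl. Ser. 2 \textbf{171} (1996), 141--172.

\bibitem{KM12} D. Kleinbock and G. A. Margulis, \emph{On effective equidistribution of expanding translates of certain orbits in the space of lattices}, in: Number theory, analysis and geometry, Springer, 2012, 385--396.

\bibitem{LP} C. A. Le\'on and F. Perron, \emph{Optimal Hoeffding bounds for discrete reversible Markov chains}, Ann. Appl. Probab. \textbf{14} (2004), 958--970.

\bibitem{PV} A. Pollington and S. Velani, \emph{Metric Diophantine approximation and ``absolutely friendly'' measures}, Selecta Math. \textbf{11} (2005), 297--307.

\bibitem{Sha} L. Shao, \emph{Khintchine dichotomy for images of self-similar measures and almost random walks}, arXiv:2610.13099.

\bibitem{Sie} C. L. Siegel, \emph{A mean value theorem in geometry of numbers}, Ann. of Math. \textbf{46} (1945), 340--347.

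\bibitem{SW} D. Simmons and B. Weiss, \emph{Random walks on homogeneous spaces and Diophantine approximation on fractals}, Invent. Math. \textbf{216} (2019), 337--394.

\bibitem{Zha} H. Zhang, \emph{On effective equidistribution for product-type self-affine measures}, arXiv:2610.22001.

\end{thebibliography}

\end{document}
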